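# Belief propagation is Bayes-optimal for planted matchings and $k$-factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** A random $k$-factor is hidden in a complete or complete bipartite graph, and every edge is observed through an arbitrary noisy channel. We prove that belief propagation asymptotically computes the posterior edge marginals, for every fixed $k$ and every noise level. This gives exact formulas for the minimum mean-squared and Hamming errors, and proves the conjectured threshold for weighted $k$-factors. We also determine the critical behaviour. At distance $\varepsilon$ from the threshold, the optimal error is $\Theta(\varepsilon^2)$ without weights, and $\exp(-(c+o(1))/\sqrt\varepsilon)$, with explicit $c$, for nondegenerate weights.

## 1. Introduction

### 1.1 The model

Fix $k\ge1$. Let $H$ be a uniformly random $k$-factor (spanning $k$-regular subgraph) of $K_n$, with $kn$ even, or of $K_{n,n}$. Write $N=|H|$ and $\sigma_e=\mathbf 1\{e\in H\}$. Call the edges of $H$ *red* and the other edges *blue*. Given $H$, we observe independent variables $W_e$, with law $P_n$ on red edges and $Q_n$ on blue edges. Set $p_e=\mathbb P(e\in H\mid W)$ and
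$$\mathrm{mmse}_n=\frac1N\sum_e\mathbb E(\sigma_e-p_e)^2,\qquad \mathrm{err}_n=\frac1N\min_{\hat H}\mathbb E|\hat H(W)\triangle H|.$$

The *weight* of $e$ is $w_e=\frac kn\frac{dP_n}{dQ_n}(W_e)$, taken to be $\infty$ on the singular part of $P_n$. Let $\nu_n$ be its law on a red edge. Our only assumption is that
$$\nu_n\to\nu\quad\text{weakly on }[0,\infty].$$
This always holds along a subsequence. Define $\beta(\nu)=k\int w^{-1/2}\,\nu(dw)\in[0,\infty]$.

| Model | $\nu$ | $\beta(\nu)$ |
|---|---|---|
| Unweighted: observe $H\cup G(n,\lambda/n)$ | $\delta_{k/\lambda}$ | $\sqrt{k\lambda}$ |
| Sparse weighted: the same graph, with red labels from $P$ and blue labels from $Q$ | law of $\frac k\lambda\frac{dP}{dQ}$ under $P$ | $\sqrt{k\lambda}\int\sqrt{dP\,dQ}$ |
| Exponential: $P_n,Q_n$ have rates $\lambda,1/n$ | uniform on $[0,k\lambda]$ | $2\sqrt{k/\lambda}$ |

### 1.2 Previous results

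Chertkov et al. [7] introduced planted matching, the case $k=1$. Semerjian, Sicuro and Zdeborová [19], and Sicuro and Zdeborová [20] for general $k$, studied it by the cavity method. They conjectured that belief propagation (BP) is asymptotically exact, and predicted the threshold $\beta=1$. The main rigorous results are as follows.

- Moharrami, Moore and Xu [16] computed the error of the maximum likelihood estimator in the exponential model with $k=1$. A noisy variant of that estimator is analysed in [23].
- Ding, Wu, Xu and Yang [8] proved the threshold for $k=1$ in the sparse model and in a class of dense models. In the exponential model with $\lambda=4-\delta$, they placed the optimal error between $e^{-C/\sqrt\delta}$ and $C\delta^{-3}e^{-2\pi/\sqrt\delta}$, and they expected an infinite-order transition for other weights too. In the unweighted model with $\lambda=1+\varepsilon$, they proved the bounds $\Omega(\varepsilon^8)$ and $O(\varepsilon)$ and asked for the true order.
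- Gaudio, Sandon, Xu and Yang [10] proved the threshold $k\lambda=1$ for unweighted $k$-factors. Their analysis of a pruning algorithm gives error $O(\varepsilon^2)$ at $k\lambda=1+\varepsilon$. Their first open problem is to find the minimum error. They also ask about weights and growing $k$.
- Lee, Pernice, Rajaraman and Zadik [12] found the MMSE for weakly dense planted graphs, a class that excludes bounded degrees. Hou and Liu [11] located thresholds for weighted sparse graphs on a logarithmic scale. Local approximation of the posterior in a geometric matching model is studied in [9].

To our knowledge, the optimal error above the threshold was not known in any of the three models in the table, even for $k=1$.

### 1.3 New results

Let $a\ge0$. Let $y$ be a multiset in $[0,\infty]$ with $\kappa<\infty$ infinite elements, whose finite elements have a finite sum. Put
$$F(z)=z^\kappa e^{az}\prod_{y_i<\infty}(1+y_iz),\qquad R_a(y)=\frac{[z^{k-1}]F}{[z^k]F}.$$
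For $k=1$ this is $1/(a+\sum y_i)$.

Let $\mu$ be a law on $[0,\infty]$. An *$r$-star with law $\mu$* consists of $r$ independent red points with law $\mu$, and an independent Poisson process of blue points with intensity $k\mu(dy)/y$ on $(0,\infty)$. Red points equal to $0$ are *hidden*, and all other points are *visible*. Let $V(\mu)$ be the law of $R_{k\mu(\{0\})}(y)$ when $y$ is a $(k-1)$-star.

Let $\mathcal X$ be the set of laws on $(0,\infty]$ with $\mathbb E[1/X]\le1$. It is weakly compact. For $\xi\in\mathcal X$, let $\nu\circledast\xi$ be the law of $wX$, where $w\sim\nu$ and $X\sim\xi$ are independent and $0\cdot\infty=0$. The BP recursion is
$$T_\nu\xi=V(\nu\circledast\xi).$$

**Theorem 1.** The iterates $T_\nu^t\delta_1$ converge to a fixed point $\xi_\nu\in\mathcal X$. Any other fixed point in $\mathcal X$ equals $\delta_\infty$. The map $\nu\mapsto\xi_\nu$ is weakly continuous, and $\xi_\nu=\delta_\infty$ if and only if $\beta(\nu)\le1$.

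For independent $w\sim\nu$ and $X,\tilde X\sim\xi_\nu$, define
$$U=wX\tilde X,\qquad m(\nu)=\mathbb E\frac1{1+U}.$$

**The algorithm.** Choose $\theta>0$ with $\nu(\{\theta\})=0$ and put $a=k\nu([0,\theta])$. Keep only the edges with $w_e>\theta$, whose expected number is $O(n)$. On this graph iterate
$$x^0_{u\to v}=1,\qquad x^{t+1}_{u\to v}=R_a\big((w_{uz}\,x^t_{z\to u})_{z\sim u,\ z\ne v}\big),$$
setting undefined expressions to $1$. Let $\hat p^{\,\theta,t}_{uv}$ be the probability with odds $w_{uv}x^t_{u\to v}x^t_{v\to u}$, and let it be $0$ on discarded edges.

**Theorem 2 (main theorem).** For every fixed $k$ and every $\nu$:

(a) BP computes the posterior marginals:
$$\lim_{\theta\to0}\lim_{t\to\infty}\lim_{n\to\infty}\frac1N\sum_e\mathbb E\big(p_e-\hat p_e^{\,\theta,t}\big)^2=0.$$
In the unweighted and sparse weighted models one may take $\theta=0$, which is ordinary BP.

(b) Given $e\in H$, the odds $p_e/(1-p_e)$ converge in law to $U$. Moreover
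$$\mathrm{mmse}_n\to\mathbb E\frac1{1+U},\qquad \mathrm{err}_n\to\mathbb E\min(1,1/U).$$

(c) Almost exact recovery, meaning $\mathrm{err}_n\to0$, is possible if and only if $\beta(\nu)\le1$.

The limiting Hamming error lies between $m(\nu)$ and $2m(\nu)$, so the next theorem describes both errors.

**Theorem 3 (critical behaviour).**

(a) Let $\nu$ vary along a sequence with $\beta(\nu)=1+\varepsilon$ and $\varepsilon\downarrow0$. Let $\ell=\log w$, where $w$ has law proportional to $w^{-1/2}\nu(dw)$. If $\ell^2$ is uniformly integrable and $\operatorname{Var}\ell\to\tau^2>0$, then
$$m(\nu)=\exp\Big(-(1+o(1))\frac{\pi\tau}{\sqrt{8\varepsilon}}\Big).$$

(b) In the unweighted model with $k\lambda=1+\varepsilon$ and $0<\varepsilon\le1$, we have $\varepsilon^2/(200k^2)\le m(\nu)\le4\varepsilon^2$.

In the exponential model $\tau=2$. For $k=1$ and $\lambda=4-\delta$, the optimal error is therefore $\exp(-(2\pi+o(1))/\sqrt\delta)$.

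**Theorem 4.** Let the host graph be $K_n$.

(a) Theorem 2 holds with $k=2$ when $H$ is a uniform Hamiltonian cycle, the model of [3].

(b) Let $k\to\infty$ with $k\le n/2$, and put $\tilde p_e=\mathbb P(e\in H\mid W_e)$. Then $N^{-1}\sum_e\mathbb E(p_e-\tilde p_e)^2=O(\log k/k)$. In particular, in the unweighted model with $k=o(n)$, we have $\mathrm{mmse}_n=\lambda/(k+\lambda)+o(1)$.

Thus the sharp all-or-nothing transition expected in [10] for growing $k$ does not occur when $k=o(n)$.

### 1.4 Method

The cavity method is known to be exact when degrees are only bounded above [18]. Exact degree constraints are harder. Perfect-matching counts are not determined by local structure [2], and here the perfectly informed fixed point $\delta_\infty$ persists above the threshold.

The proof has two main steps. First, an exchange coupling and a conservation law rule out any further fixed point (Section 3). Second, erasing a few observations destroys the fixed point $\delta_\infty$. The erased observations influence the surviving edges only through a degree sequence of small entropy, so little information is lost (Section 5).

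Comparing BP fixed points as statistical experiments follows [1, 22]. The conservation law was suggested by the concavity of the Bethe entropy [21]. Random pinning comes from [17], and the cosine test functions come from the front-propagation picture of [6, 19].

## 2. Stars and experiments

An *experiment* is a pair of laws $(P^1,P^0)$ for an observation of a colour, where $1$ is red and $0$ is blue. Under $P^1$, the likelihood ratio $X=dP^1/dP^0$ has a law $\xi\in\mathcal X$. Under $P^0$ it has law $\xi(dx)/x$ on $(0,\infty)$, with the remaining mass at $0$. Every $\xi\in\mathcal X$ arises in this way.

For a law $\mu$ on $[0,\infty]$, let $\rho_\mu$ be the image of $y^{-1/2}\mu(dy)|_{(0,\infty)}$ under $y\mapsto\log y$. Then $\rho_{\nu\circledast\xi}=\rho_\nu*\rho_\xi$. Define
$$u_\xi(s)=\int\min\big(e^{-s/2}dP^1,\,e^{s/2}dP^0\big)=\int e^{-|h-s|/2}\rho_\xi(dh).\tag{1}$$
This function determines $\xi$ and is continuous in $\xi$. It satisfies $u_\xi(s)\le e^{-|s|/2}$.

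By Blackwell's theorem [4], the following are equivalent, and we then write $\xi\preceq\xi'$:

- the experiment $\xi$ can be simulated from the experiment $\xi'$;
- $u_\xi\ge u_{\xi'}$ everywhere;
- some coupling of $X\sim\xi$ and $X'\sim\xi'$ satisfies $\mathbb E[1/X'\mid X]\le1/X$.

This order is closed, with least element $\delta_1$ and greatest element $\delta_\infty$. Monotone sequences converge, by compactness and (1).

**Lemma 5.** Consider an $r$-star with law $\mu$, where $r\in\{k-1,k\}$. Let $a=k\mu(\{0\})$. Let $y$ be the uncoloured visible points, of which $\kappa$ are infinite.

(a) Given $y$, the set $S$ of finite visible red points has probability proportional to
$$\frac{a^{r-\kappa-|S|}}{(r-\kappa-|S|)!}\prod_{i\in S}y_i.$$

(b) $R_a(y)$ is the likelihood ratio of $r=k-1$ against $r=k$. Hence $V(\mu)\in\mathcal X$.

(c) The map $V$ is continuous. If $a>0$, then $V(\mu)(\{\infty\})=0$.

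*Proof.* Use as reference measure the Poisson law for the finite points, and counting measure for $\kappa$ and $S$. By the Mecke formula, the joint density is the expression in (a) multiplied by
$$\frac{r!}{k^r}\cdot\frac{(k\mu(\{\infty\}))^\kappa}{\kappa!}.$$
This proves (a). The expression in (a) sums over $S$ to $[z^r]F$, and $r!/k^r$ is the same for $r=k-1$ and $r=k$. This proves (b).

For (c), the coefficients of $e^{az}\prod_{\rm blue}(1+y_iz)$ up to degree $k$ are polynomials in the blue power sums $a+\sum y_i,\sum y_i^2,\dots,\sum y_i^k$. These have joint Laplace transform
$$\exp\Big(-k\int_{[0,\infty]}\frac{1-e^{-t_1y-\dots-t_ky^k}}{y}\,\mu(dy)\Big).$$
The integrand extends continuously to $[0,\infty]$, so their law is continuous in $\mu$. After normalisation, each red point contributes the factor $(1+yz)/(1+y)$, which is also continuous on $[0,\infty]$. For a $(k-1)$-star, $[z^{k-1}]F>0$ almost surely, so the law of the ratio is continuous. If $a>0$, then $[z^k]F>0$ as well. ∎

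Take a star with law $\nu$ and points $w_i$. *Decorate* it by performing an independent experiment $\xi$ on the colour of each visible point, with likelihood ratio $X_i$. Points with $X_i=0$ are blue and independent of the rest, so we discard them.

The products $y_i=w_iX_i$ form a star with law $\nu\circledast\xi$. The blue intensity of the data at a point is $k/y_i$ times its red law. So, given the $y_i$, the remaining data say nothing about the colours or about $r$. Thus $T_\nu\xi$ is the following experiment: *observe a decorated star, with $r=k-1$ if the colour is red and $r=k$ if it is blue.*

It follows that $T_\nu$ preserves $\preceq$. It is continuous by Lemma 5(c). Hence $T_\nu^t\delta_1$ increases to a fixed point $\xi_\nu$, and
$$T_\nu\zeta\preceq\zeta\ \Longrightarrow\ \xi_\nu\preceq\zeta.\tag{2}$$
Since $1/(1+cx)$ is a concave nondecreasing function of $1/x$, we also have
$$\xi_\nu\preceq\zeta\ \Longrightarrow\ m(\nu)\ge\mathbb E\frac1{1+wX\tilde X}\quad\text{for independent }w\sim\nu,\ X,\tilde X\sim\zeta.\tag{3}$$

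Write $\nu^\theta$ for the law of $\max(w,\theta)$.

**Lemma 6.** If $\nu'=\nu^\theta$, or if $\nu'$ is obtained from $\nu$ by moving mass to $\infty$, then $\xi_\nu\preceq\xi_{\nu'}$.

*Proof.* By (2), it suffices to obtain $T_{\nu'}\xi$ from $T_\nu\xi$ by giving the observer more information. To move mass to $\infty$, reveal each point and its colour with a probability depending only on its weight.

To obtain $\nu^\theta$, flag all red points with $w<\theta$, including hidden ones. Flag each blue point with $w<\theta$ with probability $w/\theta$. Add $\mathrm{Poisson}(k\nu(\{0\})/\theta)$ flagged blue points of weight $0$. Show and decorate all flagged points. They have red law $\nu(dw)$ and blue intensity $k\nu(dw)/\theta$, so they act as points of weight $\theta$. Unflagged points below $\theta$ are blue and uninformative. ∎

## 3. Uniqueness of the fixed point

### 3.1 An exchange coupling

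Fix $a$ and $y$ with $0<R_a(y)<\infty$, and let $I$ index the finite visible points. Give the disjoint union $I\sqcup[0,a]$ the measure with mass $y_i$ at $i$ and Lebesgue measure on the interval. Let $\Lambda_r$ be the law on $r$-subsets obtained by normalising the product measure on tuples of distinct elements.

Take $r=k-1-\kappa$. By Lemma 5(a), $\Lambda_r$ and $\Lambda_{r+1}$ describe the posterior colourings of a $(k-1)$-star and a $k$-star. Elements of $[0,a]$ stand for hidden points.

Draw $S\sim\Lambda_r$ and $S'\sim\Lambda_{r+1}$ independently, and choose $j^*$ uniformly in $S'\setminus S$. Then
$$S\cup\{j^*\}\sim\Lambda_{r+1}.\tag{4}$$
Indeed, given $S\cap S'$ and $S\cup S'$, the symmetric difference is split uniformly into two parts whose sizes differ by one. Moving a uniform element from the larger part to the smaller gives another uniform split. (Compare the coupling of conditioned Bernoulli vectors in [5].) Put $q_j(y)=\mathbb P(j^*=j)$ for $j\in I$.

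Now let $y$ be a $k$-star, and let $y^{-i}$ be $y$ without point $i$. The posterior probability $b_i$ that $i$ is red satisfies
$$\frac{b_i}{1-b_i}=y_iR_a(y^{-i}).\tag{5}$$
Let $S,S'$ now be two independent samples from $\Lambda_{k-\kappa}$. Conditioning on $i\in S\setminus S'$ gives
$$c_{ij}:=b_i(1-b_i)\,q_j(y^{-i})=\mathbb E\,\frac{\mathbf 1\{i\in S\setminus S',\ j\in S'\setminus S\}}{|S'\setminus S|},$$
where $c_{ij}=0$ if $b_i\in\{0,1\}$ or $i=j$. Since $|S'\setminus S|=|S\setminus S'|$,
$$\sum_{i\in I}c_{ij}\le\mathbb P(j\in S'\setminus S)=b_j(1-b_j).\tag{6}$$
If $a>0$ and $0<b_j<1$, the inequality is strict. This is because, given $j\in S'\setminus S$, the set $S\setminus S'$ contains a hidden point with positive probability.

### 3.2 The conservation law

**Proposition 7.** Every fixed point $\xi'\in\mathcal X$ of $T_\nu$ equals $\xi_\nu$ or $\delta_\infty$. If $\nu(\{0\})>0$, then $T_\nu^t\delta_\infty\to\xi_\nu$.

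*Proof.* The second claim follows from the first: $T_\nu^t\delta_\infty$ decreases to a fixed point, which is not $\delta_\infty$ by Lemma 5(c).

Write $\xi=\xi_\nu$ and $a=k\nu(\{0\})$. By (2), $\xi\preceq\xi'$, so we may assume $\xi\neq\delta_\infty$. We may also assume $\nu((0,\infty))>0$, since otherwise $T_\nu$ is constant.

*Step 1: an extremal coupling.* Let $\mathcal C$ be the set of couplings $\pi$ of $\xi$ and $\xi'$ with $\mathbb E[1/X'\mid X]\le1/X$. It is nonempty. It is compact, because the marginals are fixed and $\mathbb E[f(X)/X']$ is lower semicontinuous for bounded continuous $f\ge0$.

Given $\pi\in\mathcal C$ and $x<\infty$, let $K^1_x$ be the law of $X'$ given $X=x$. Let $K^0_x(dx')=(x/x')K_x^1(dx')$ on $(0,\infty)$, with the remaining mass at $0$. This realises $\xi'$ as a two-stage experiment. First observe $X$, and then observe $X'\sim K^\sigma_X$, where $\sigma$ is the colour. The second stage has likelihood ratio $X'/X$.

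We measure the second stage by the symmetric divergence
$$\Delta(P,Q)=\int\frac{(dP-dQ)^2}{2(dP+dQ)}=\mathbb E_P\,\frac{dP/dQ-1}{dP/dQ+1}\in[0,1].$$
Its integrand is homogeneous of degree one, and strictly convex on the segment $dP+dQ=1$. Put
$$d(x)=\Delta(K^1_x,K_x^0),\qquad g(x)=\mathbb E\frac{\mathbf 1\{w>0\}}{1+wx\tilde X}\quad(w\sim\nu,\ \tilde X\sim\xi).$$
The function $g$ is continuous, positive on $(0,\infty)$, and zero at $\infty$. Therefore
$$\Psi(\pi)=\mathbb E[g(X)d(X)]=\mathbb E_\pi\Big[g(X)\frac{X'-X}{X'+X}\Big]$$
is the integral of a bounded continuous function. Choose $\pi\in\mathcal C$ minimising $\Psi$.

*Step 2: one BP step does not increase $\Psi$.* Decorate a star with the two-stage experiment. Let $X_{\rm out}=R_a(y)$ be the likelihood ratio of the first-stage data $(w_i,X_i)$, and let $X'_{\rm out}$ be that of all the data. Since $\xi$ and $\xi'$ are fixed points, the law $\pi^+$ of $(X_{\rm out},X'_{\rm out})$ for a $(k-1)$-star lies in $\mathcal C$.

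Condition on first-stage data with $0<X_{\rm out}<\infty$. Put
$$K^S=\bigotimes_{i\in I\cap S}K^1_{X_i}\otimes\bigotimes_{i\in I\setminus S}K^0_{X_i}.$$
By (4), the second-stage data have law $L^1=\mathbb EK^S$ for a $(k-1)$-star and $L^0=\mathbb EK^{S\cup\{j^*\}}$ for a $k$-star. Their likelihood ratio is $X'_{\rm out}/X_{\rm out}$. The products $K^S$ and $K^{S\cup\{j^*\}}$ differ in at most one factor, so convexity gives
$$\Delta(L^1,L^0)\le\sum_{j\in I}q_j(y)\,d(X_j).\tag{7}$$

Removing one of the $k$ red points from a decorated $k$-star leaves a decorated $(k-1)$-star, independent of the removed pair $(w_i,X_i)$. Both $X_i$ and $R_a(y^{-i})$ have law $\xi$. By (5), the conditional mean of $(1-b_i)\mathbf 1\{w_i>0\}$ is therefore $g(R_a(y^{-i}))$ given the other points, and $g(X_i)$ given $X_i$. Also, the expectation of a sum over visible red points equals that of the sum over all points weighted by $b_i$.

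Writing $\mathbb E_r$ for expectation over an $r$-star, we get from (7) and (6)
$$\begin{aligned}
\Psi(\pi^+)&=\mathbb E_{k-1}\big[g(X_{\rm out})\Delta(L^1,L^0)\big]\\
&\le\mathbb E_{k-1}\Big[g(X_{\rm out})\sum_jq_j(y)d(X_j)\Big]=\frac1k\,\mathbb E_k\sum_{i,j}c_{ij}\,d(X_j)\\
&\le\frac1k\,\mathbb E_k\sum_jb_j(1-b_j)\,d(X_j)=\Psi(\pi).
\end{aligned}$$
By minimality, both inequalities are equalities.

*Step 3: the case $a>0$.* Strictness in (6) forces $\Psi(\pi)=0$. Hence $d(X)=0$ almost surely on $\{X<\infty\}$, so $X'=X$ and $\xi'=\xi$.

*Step 4: the case $a=0$.* Equality holds in (7) almost surely on $\{X_{\rm out}<\infty\}$. This is exactly the event that the $(k-1)$-star $y$ has a blue point.

The mixtures $L^1,L^0$ are now countable. Every pair $(S,j)$ with $S\subset I$, $|S|=r$ and $j\in I\setminus S$ has positive weight, since $S'=S\cup\{j\}$ is possible. By strict convexity, all the nonzero density pairs $(dK^S,dK^{S\cup\{j\}})$ are proportional to $(dL^1,dL^0)$ almost everywhere. Taking $S$ to be the true red set, we find that almost surely
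$$\frac{X'_{\rm out}}{X_{\rm out}}=\frac{X_j}{X_j'}\qquad\text{for every blue point }j.\tag{8}$$

So all blue points have the same ratio $X_j'/X_j$. They form a marked Poisson process of nonzero intensity, so this ratio is a deterministic constant $c\in[0,\infty)$. Otherwise two different ratios would occur with positive probability. Hence $K_x^0=\delta_{cx}$ for $\xi$-almost every finite $x$.

If $c=0$, then $K_x^1=\delta_\infty$, and so $\xi'=\delta_\infty$. If $c>0$, then $c\le1$ and $K^1_x=c\delta_{cx}+(1-c)\delta_\infty$. This gives $\xi'((0,\infty))=c\,\xi((0,\infty))$. But (8) shows that $X'_{\rm out}$ is finite whenever $X_{\rm out}$ is. Thus $c=1$ and $\xi'=\xi$. ∎

## 4. The threshold and continuity

**Lemma 8.** If $\nu(\{0\})=0$, then $u=u_{\xi_\nu}$ satisfies
$$u(s)\le k\int u(-s-\ell)\,\rho_\nu(d\ell).\tag{9}$$
If $\beta(\nu)\le1$, then $\xi_\nu=\delta_\infty$.

*Proof.* Let $\mu=\nu\circledast\xi_\nu$. By (1), $u(s)$ is the least value of
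$$e^{-s/2}P^1(\text{say blue})+e^{s/2}P^0(\text{say red})$$
over tests for the star experiment with law $\mu$. Use the test that says blue when at least $k$ points exceed $e^{-s}$. An error under $P^1$ requires a blue point above $e^{-s}$. An error under $P^0$ requires a red point at or below $e^{-s}$. Union bounds give
$$u(s)\le k\int_{h>-s}e^{-(h+s)/2}\rho_\mu(dh)+k\int_{h\le-s}e^{(h+s)/2}\rho_\mu(dh),$$
which is (9).

If $\xi_\nu\ne\delta_\infty$, then $\rho_\mu\ne0$, and the Poisson union bound is strict for all large $s$. Integrating (9) gives $\int u<\beta(\nu)\int u$, so $\beta(\nu)>1$. Finally, $\beta(\nu)\le1$ implies $\nu(\{0\})=0$, so the second claim follows. ∎

**Lemma 9.** Let $K\ge1$, $L\ge4K$, $\omega=\pi/(2L)$ and $0<\eta\le1$. Suppose that a measure $\rho\le\rho_\nu$ supported in $[-K,K]$ satisfies $k\,|\int e^{i\omega\ell}\rho(d\ell)|\ge1+\eta$. Then
$$m(\nu)\ge c_k\,\eta^2e^{-L-4K},$$
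where $c_k>0$ depends only on $k$.

*Proof.* Let $\nu'$ have $\rho_{\nu'}=\rho$, with all its remaining mass at $\infty$. The argument of $\int e^{i\omega\ell}\rho(d\ell)$ is $\omega c$ for some $|c|\le K$. Put
$$f(x)=\cos(\omega x)\mathbf 1\{|x|\le L\},\qquad A=\frac{\eta}{8k}e^{-L/2-2K}.$$
Define $\zeta$ by $\rho_\zeta(dh)=Af(h+c/2)\,dh$, with the remaining mass at $\infty$. Then $\int e^{\pm h/2}d\rho_\zeta\le\eta e^{-K}/(4k)$, so $\zeta\in\mathcal X$. Since $\int e^{\pm\ell/2}d\rho\le e^K$, the law $\mu=\nu'\circledast\zeta$ satisfies $\int e^{\pm h/2}d\rho_\mu\le\eta/(4k)$.

In a $(k-1)$-star with law $\mu$, consider the event that all red points are infinite and there is exactly one blue point $y$. On this event the output is $1/y$. Therefore
$$\rho_{T_{\nu'}\zeta}(dh)\ge\Big(1-\frac\eta{4k}\Big)^{k-1}e^{-\eta/4}\,k\rho_\mu(-dh)\ge(1-\eta/2)\,k\rho_\mu(-dh).$$
Note that $f(x)\ge\cos\omega x$ for $|x|\le3L$. For $x=h+c/2\in[-L,L]$, the density of the right side is
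$$(1-\eta/2)\,kA\int f(x+\ell-c)\,\rho(d\ell)\ge(1-\eta/2)(1+\eta)A\cos\omega x\ge Af(x).$$
Thus $\rho_{T_{\nu'}\zeta}\ge\rho_\zeta$, and (1) gives $T_{\nu'}\zeta\preceq\zeta$. By Lemma 6 and (2), $\xi_\nu\preceq\xi_{\nu'}\preceq\zeta$. Now (3) yields
$$m(\nu)\ge\int\frac{(\rho*\rho_\zeta*\rho_\zeta)(dh)}{2\cosh(h/2)}.$$
We have $f*f\ge L/12$ on $[-L,L]$, and $\rho(\mathbb R)\ge1/k$. So the convolution has density at least $A^2/(3k)$ on $[-1,1]$. ∎

**Proof of Theorem 1.** Convergence and uniqueness are already proved, as is the case $\beta(\nu)\le1$ of the last claim. Let $\nu_j\to\nu$.

First suppose that $\beta(\nu)>1$. We show that $\xi_{\nu_j}$ cannot tend to $\delta_\infty$. Choose $\theta>0$ with $\beta(\nu^\theta)>1$, and a continuous compactly supported $\chi:\mathbb R\to[0,1]$ with $k\int\chi\,d\rho_{\nu^\theta}>1$. For all large $j$, Lemma 9 applies to $\nu_j^\theta$ with $\rho=\chi\rho_{\nu_j^\theta}$ and fixed $K,L,\eta$. Hence $m(\nu_j^\theta)$ is bounded away from zero. If $\xi_{\nu_j}\to\delta_\infty$, then Lemma 6 gives $\xi_{\nu_j^\theta}\to\delta_\infty$. All weights under $\nu_j^\theta$ are at least $\theta$, so $m(\nu_j^\theta)\to0$, a contradiction. Taking $\nu_j=\nu$ shows that $\xi_\nu\ne\delta_\infty$.

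For continuity, pass to a subsequence with $\xi_{\nu_j}\to\xi$ and $\nu_j\circledast\xi_{\nu_j}\to\mu$. Then $\xi=V(\mu)$. If $\xi=\delta_\infty$, the previous paragraph gives $\beta(\nu)\le1$, so $\xi=\xi_\nu$.

Suppose that $\xi\ne\delta_\infty$. If $\nu(\{0\})>0$, then $\mu(\{0\})\ge\nu(\{0\})\,\xi((0,\infty))>0$, and so $\xi(\{\infty\})=0$. In all cases, the product $0\cdot\infty$ has probability zero under $\nu\otimes\xi$. Thus $\mu=\nu\circledast\xi$, and $\xi$ is a fixed point of $T_\nu$. Proposition 7 gives $\xi=\xi_\nu$. ∎

The same observation about $0\cdot\infty$ shows that **the law of $U$, and hence $m(\nu)$, is continuous in $\nu$**. Also, $m(\nu)=0$ if and only if $\beta(\nu)\le1$.

## 5. Proof of the main theorem

### 5.1 The error of BP

Given $H$, each blue edge independently has weight in $dw\subset(0,\infty)$ with probability $k\nu_n(dw)/(nw)$. The graph $H$ converges locally to the $k$-regular tree.

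Let $\nu_\theta$ be the law of $w\mathbf 1\{w>\theta\}$. The standard breadth-first exploration shows that the graph $\{w_e>\theta\}$, seen from one of its red or blue edges, converges locally to the following tree. Beyond each red edge lies an independent $(k-1)$-star with law $\nu_\theta$, and beyond each blue edge lies an independent $k$-star. Visible points are the child edges.

By Section 2 and induction, the depth-$t$ message on this tree is the likelihood ratio of the experiment $T_{\nu_\theta}^t\delta_1$. Messages into red edges are positive, and messages into blue edges are finite. So no indeterminate expression occurs, and the messages are almost surely continuous in the weights.

It follows that the BP odds of a red edge converge in law to $U_t=wX_t\tilde X_t$, where $w\sim\nu_\theta$ and $X_t,\tilde X_t\sim T^t_{\nu_\theta}\delta_1$ are independent. On $(0,\infty)$, the intensity of blue edges with BP odds $x$, divided by $N$, tends to $1/x$ times the law of $U_t$. Adding the red and blue contributions,
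$$\frac1N\sum_e\mathbb E\big(\sigma_e-\hat p_e^{\,\theta,t}\big)^2\to\mathbb E\frac1{(1+U_t)^2}+\mathbb E\frac{U_t}{(1+U_t)^2}=\mathbb E\frac1{1+U_t}.\tag{10}$$
This tends to $m(\nu_\theta)$ as $t\to\infty$, and then to $m(\nu)$ as $\theta\to0$. In the two sparse models, $\nu_n=\nu$ and the blue intensity is finite, so the argument also works with $\theta=0$.

### 5.2 The lower bound

We use McKay's enumeration theorems [14, 15] in the following special case. Let $G$ be a subgraph of the host with maximum degree at most $\log n$. Let $D$ be a degree sequence bounded by $k$, with even sum $2M=\Theta(n)$. In the bipartite case, assume that the two sides have equal sums. Then the number of subgraphs of the host with degrees $D$ and no edge in $G$ is, uniformly,
$$\mathcal N(D)=\frac{C_M}{\prod_vD_v!}\,e^{-\gamma(D)+o(1)}.\tag{11}$$
For $K_n$,
$$C_M=(2M-1)!!,\qquad\gamma=b+b^2+\frac1{2M}\sum_{uv\in G}D_uD_v,\qquad b=\frac1{4M}\sum_vD_v(D_v-1).$$
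For $K_{n,n}$,
$$C_M=M!,\qquad\gamma=\frac{\sum_{\rm left}D_v(D_v-1)\,\sum_{\rm right}D_v(D_v-1)}{2M^2}+\frac1M\sum_{uv\in G}D_uD_v.$$
In both cases, changing a bounded number of entries of $D$ changes $\gamma$ by $o(1)$.

We allow side information, for use in Section 7.

**Proposition 10.** Let $J$ be any discrete random variable, jointly distributed with $(H,W)$, of entropy $o(n)$. Then
$$\liminf_n\frac1N\sum_e\mathbb E\operatorname{Var}(\sigma_e\mid W,J)\ge m(\nu).$$

*Proof. Step 1: make the graph sparse.* Among edges with $0<w_e<\theta$, flag every red edge, and flag each blue edge independently with probability $w_e/\theta$. Adding the flags to $W$ can only help the observer. Flagged edges now have weight $\theta$, and unflagged edges below $\theta$ have weight $0$. So $\nu_n$ becomes $\nu_n^\theta$. By continuity of $m$, we may assume that all $\nu_n$ are supported on $[\theta,\infty]$ for a fixed $\theta>0$.

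*Step 2: erase.* Fix $\alpha\in(0,1)$. Independently for each edge, let $Y_e=0$ with probability $\alpha$, and $Y_e=w_e$ otherwise. Let $G=\{e:Y_e>0\}$, and let $D$ be the degree sequence of $H\setminus G$. Each $D_v$ is $\mathrm{Bin}(k,\alpha)$. So $D$ has entropy at most $2Nh_2(\alpha)$, where $h_2$ is the binary entropy in nats.

Given $(Y,D)$, the constraint on $H$ splits into two: $H\cap G$ has degrees $k-D$, and $H\setminus G$ has degrees $D$. The likelihood is a product over edges, so these two parts are conditionally independent. On $G$, the weight $Y_e$ is a sufficient statistic for $W_e$. Hence $\sigma_G=(\sigma_e)_{e\in G}$ is independent of $W$ given $(Y,D)$. With $Z=(W,J)$, the conditional mutual information therefore satisfies
$$I(\sigma_G;Z\mid Y)\le2Nh_2(\alpha)+o(n).\tag{12}$$

*Step 3: pin.* Let $S_s$ contain each edge of $G$ independently with probability $s$. Let $\mathcal F_s$ be generated by $(Y,S_s,\sigma_{S_s})$. Put $\phi(s)=I(\sigma_{S_s};Z\mid Y,S_s)$, which is bounded by (12).

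Given $Y$, this quantity is a multilinear function of the inclusion probabilities. Differentiate it, and apply the chain rule and Pinsker's inequality:
$$\phi'(s)=\frac1{1-s}\sum_eI\big(\sigma_e\mathbf 1\{e\in G\};Z\mid\mathcal F_s\big)\ge2\,\mathbb E\sum_{e\in G}\big(\mathbb E[\sigma_e\mid\mathcal F_s,Z]-\mathbb E[\sigma_e\mid\mathcal F_s]\big)^2.$$
Put $v_n(s)=N^{-1}\mathbb E\sum_{e\in G}\operatorname{Var}(\sigma_e\mid\mathcal F_s)$. Then
$$\sum_e\mathbb E\operatorname{Var}(\sigma_e\mid Z)\ge\mathbb E\sum_{e\in G}\operatorname{Var}(\sigma_e\mid\mathcal F_s,Z)\ge Nv_n(s)-\tfrac12\phi'(s).$$
Averaging over $s\in[0,\delta]$ gives
$$\frac1N\sum_e\mathbb E\operatorname{Var}(\sigma_e\mid Z)\ge\frac1\delta\int_0^\delta v_n(s)\,ds-\frac{h_2(\alpha)}\delta-o(1).\tag{13}$$

*Step 4: the erased model is local.* Put $\nu_{\alpha,s}=\alpha\delta_0+(1-\alpha)(s\delta_\infty+(1-s)\nu)$ and $a=k\alpha$. We claim that
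$$\liminf_nv_n(s)\ge m(\nu_{\alpha,s})-\alpha.\tag{14}$$

The observation $Y_f$ has likelihood ratio $nY_f/k$ when $f\in G$, and $\alpha(1+O(1/n))$ when $f\notin G$. Sum the posterior of $H$ over $H\setminus G$. The posterior of $\sigma_G$ given $Y$ is then proportional to
$$\prod_{f\in G}Y_f^{\sigma_f}\cdot(a_n/n)^M\,\mathcal N(D),\qquad a_n\to a,\tag{15}$$
where $D$ and $M=\frac12\sum D_v$ are determined by $\sigma_G$. Edges of infinite weight are forced to be red and are omitted from the product.

Fix $t\ge1$. For $e\in G$, let $B$ be the set of edges at distance less than $t$ from $e$ in the line graph of $G$. Let $p_e^+$ be the probability that $e$ is red, given $\mathcal F_s$ and the colours of $G\setminus B$. Extra conditioning lowers expected variance, so
$$v_n(s)\ge\mathbb E\big[(1-p_e^+)\mathbf 1\{e\in G\}\bigm|e\in H\big].$$

The size of $B$ is tight. With probability $1-o(1)$, the edges within distance $t$ of $e$ form a tree, $G$ has maximum degree at most $\log n$, and the true value of $M$ is $(\alpha+o(1))N$. In this range $(a_n/n)\,C_{M+1}/C_M\to a^2$ for both hosts. By (11) and (15), the conditional law of the colours on $B$ is proportional to
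$$(1+o(1))\prod_{f\in B}Y_f^{\sigma_f}\prod_{v\text{ incident to }B}\frac{a^{D_v}}{D_v!},$$
uniformly over colourings that respect the pins and have $D\ge0$.

Without the factor $1+o(1)$, this is a Markov field on a tree. Summing from the leaves gives exactly the recursion $R_a$, with input $\infty$ on known red edges and $0$ on known blue edges. The local limit is the tree of Section 5.1 with law $\nu_{\alpha,s}$. Therefore
$$\liminf_nv_n(s)\ge\mathbb E\frac{\mathbf 1\{w>0\}}{1+wX\tilde X},\qquad w\sim\nu_{\alpha,s},\quad X,\tilde X\sim T^t_{\nu_{\alpha,s}}\delta_\infty.$$
Since $\alpha>0$, Proposition 7 gives $T^t_{\nu_{\alpha,s}}\delta_\infty\to\xi_{\nu_{\alpha,s}}$. This proves (14).

*Step 5: take limits.* Insert (14) into (13), using Fatou's lemma. Let $\alpha\to0$ and then $\delta\to0$. Continuity of $m$ completes the proof. ∎

**Proof of Theorem 2.** Proposition 10 and (10) give $\mathrm{mmse}_n\to m(\nu)$. Part (a) now follows from the identity
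$$\mathbb E(\sigma_e-\hat p_e)^2=\mathbb E(\sigma_e-p_e)^2+\mathbb E(p_e-\hat p_e)^2.$$
By edge-transitivity of the host, $\mathbb E[(p_e-\hat p_e)^2\mid e\in H]$ is at most the normalised sum in (a). So the limit law of the BP odds transfers to the true odds. Finally,
$$\mathrm{err}_n=\frac1N\sum_e\mathbb E\min(p_e,1-p_e)=\mathbb E\Big[\min\Big(1,\frac{1-p_e}{p_e}\Big)\Bigm|e\in H\Big]\to\mathbb E\min(1,1/U).$$
Part (c) follows from Theorem 1. ∎

## 6. Proof of Theorem 3

In part (a), put $c=\mathbb E\ell$, which is bounded, and $\bar\ell=\ell-c$. Let $L$ be of order $\varepsilon^{-1/2}$, and put $\omega=\pi/(2L)$. Fix a small $\gamma>0$. Uniform integrability gives
$$\mathbb Ee^{i\omega\bar\ell}=1-\frac{\pi^2\tau^2}{8L^2}+o(\varepsilon),\qquad\mathbb P(|\bar\ell|>\gamma L/2)=o(\varepsilon).\tag{16}$$

**Lower bound in (a).** Take $L=(1+\gamma)\pi\tau/\sqrt{8\varepsilon}$ and $K=\gamma L$. Let $\rho$ be the restriction of $\rho_\nu$ to $[-K,K]$. By (16), for small $\varepsilon$,
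$$k\Big|\int e^{i\omega\ell}d\rho\Big|\ge(1+\varepsilon)\Big(1-\frac\varepsilon{(1+\gamma)^2}-o(\varepsilon)\Big)\ge1+\gamma\varepsilon.$$
Lemma 9 gives $m(\nu)\ge c_k\gamma^2\varepsilon^2e^{-(1+4\gamma)L}$.

**Upper bound in (a).** Take $L=(1-\gamma)\pi\tau/\sqrt{8\varepsilon}$. Put $u=u_{\xi_\nu}$ and $v(s)=u(s-c/2)$. By (9), for a constant $C$,
$$v(s)\le(1+\varepsilon)\,\mathbb Ev(-s-\bar\ell),\qquad v(s)\le Ce^{-|s|/2}.$$
On $|s|\le(1-\gamma)L$ we have $\cos\omega s\ge\gamma$. Let $A$ be the maximum of $v(s)/\cos\omega s$ on this interval, and put $A_0=C\gamma^{-1}e^{-(1-2\gamma)L/2}$.

Suppose that $A>A_0$. Then the maximum is attained at some $s_0$ with $|s_0|\le(1-2\gamma)L$. Moreover, for all $s$,
$$v(s)\le A\cos\omega s+2A\,\mathbf 1\{|s|>(1-\gamma)L\}.$$
Applying the recursive inequality at $s_0$ and using (16),
$$\cos\omega s_0\le(1+\varepsilon)\Big(1-\frac\varepsilon{(1-\gamma)^2}\Big)\cos\omega s_0+o(\varepsilon).$$
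This is impossible for small $\varepsilon$. Hence $v\le A_0$ everywhere, and $\|u\|_2^2\le2LA_0^2+2C^2e^{-L}$.

The convolution of $e^{-|h|/2}$ with itself is $(2+|h|)e^{-|h|/2}$, which exceeds $1/(2\cosh(h/2))$. So, by (1),
$$m(\nu)=\int\frac{(\rho_\nu*\rho_{\xi_\nu}*\rho_{\xi_\nu})(dh)}{2\cosh(h/2)}\le(\rho_\nu*u*u)(0)\le\frac{1+\varepsilon}k\|u\|_2^2=O_\gamma\big(Le^{-(1-2\gamma)L}\big).$$
Letting $\gamma\to0$ in the two bounds proves (a).

**Part (b).** Here $w=k/\lambda$. For the upper bound, which also follows from [10], put $q=\xi_\nu((0,\infty))$. A $k$-star has positive output exactly when some red point is finite. So $\mathbb E[1/X]=1-(1-q)^k\le kq$. A $(k-1)$-star has finite output exactly when it has a blue point. So
$$q=1-e^{-\lambda\mathbb E[1/X]}\le1-e^{-(1+\varepsilon)q}.$$
Hence $q\le2\varepsilon$, and $m(\nu)\le q^2\le4\varepsilon^2$.

For the lower bound, put $x_0=\sqrt{\lambda/k}$, $q=\varepsilon/(10k)$ and $\zeta=q\delta_{x_0}+(1-q)\delta_\infty\in\mathcal X$. Consider the event that all red points are infinite and there is exactly one blue point. It gives $T_\nu\zeta$ an atom at $x_0$ of mass at least
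$$(1-q)^{k-1}\,q\sqrt{1+\varepsilon}\;e^{-q\sqrt{1+\varepsilon}}\ge q.$$
So $T_\nu\zeta\preceq\zeta$ by (1). Since $wx_0^2=1$, (2) and (3) give $m(\nu)\ge q^2/2$. ∎

## 7. Proof of Theorem 4

**(a)** A Hamiltonian cycle has the same local limit as a random 2-factor, so (10) still holds. It remains to prove the lower bound on the MMSE.

Start from the 2-factor model $(H,W)$. There are $\Theta(n!/\sqrt n)$ 2-factors of $K_n$. So the expected number of $j$-cycles in $H$ is $O\big(j^{-1}\sqrt{n/(n-j+1)}\big)$, and the expected total number of cycles is $O(\log n)$.

Delete a uniform edge from each cycle. Join the resulting paths in a uniform cyclic order, with uniform orientations. By symmetry, the result $H'$ is a uniform Hamiltonian cycle. The list $J$ of deleted and added edges has entropy $O(\log^2n)$.

Given $(W,J)$, resample the observations on $H\triangle H'$ according to their new colours. This produces the Hamiltonian model with signal $H'$. Any $[0,1]$-valued estimator of $H'$ thus gives an estimator of $H$ from $(W,J)$, whose total expected squared error is larger by at most $\mathbb E|H\triangle H'|=o(n)$. Proposition 10 gives the lower bound $m(\nu)$. The rest of the proof of Theorem 2 is unchanged.

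**(b)** Put $q=k/(n-1)$. Our model is the model with prior $G(n,q)$, conditioned on $k$-regularity. By the enumeration of regular graphs, completed for all degrees in [13], this event has probability
$$(\sqrt2e^{1/4}+o(1))\,\mathbb P(\mathrm{Bin}(n-1,q)=k)^n=e^{-O(n\log k)}.$$
So the relative entropy of our law of $(H,W)$ with respect to the unconditioned law is $O(n\log k)$.

The unconditioned posterior is a product measure with marginals $\tilde p_e$. Apply the chain rule, superadditivity of relative entropy against a product measure, and Pinsker's inequality. This gives
$$2\sum_e\mathbb E(p_e-\tilde p_e)^2=O(n\log k).$$
Divide by $N=kn/2$. It follows that $\mathrm{mmse}_n=\mathbb E[1-\tilde p_e\mid e\in H]+o(1)$. In the unweighted model with $k=o(n)$, this equals $\lambda/(k+\lambda)+o(1)$. ∎
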